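\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\YY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\st}{\operatorname{st}}

\begin{document}
\title{Colouring theorems are density theorems in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge2$ and let $\FF$ be an arbitrary family of $k$-point subsets of $\R^d$, each with mutual distances at least $1$. We prove that dense measurable sets must contain a congruent copy of a member of $\FF$ if and only if finite measurable colourings must contain a monochromatic one, and that this happens if and only if nil-Bohr sets must contain one. Thus the counterexamples of Bourgain and Graham, together with their nilpotent analogues, account for every failure of a density theorem of this kind. The result is false for $d=1$. The main analytic step is to control the number of congruent copies of a configuration by a local Gowers norm, uniformly over all shapes and sizes.
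\end{abstract}
\maketitle

\section{Introduction}

Results of Ramsey theory often come in two strengths. A colouring theorem finds a configuration from a given family in some cell of every finite partition, while a density theorem finds it in every set of positive density. The theorems of van der Waerden and Szemer\'edi are the model pair. The second kind of statement implies the first, but not conversely. K\v{r}\'i\v{z} \cite{Kr} constructed a set $S\subseteq\mathbb N$ such that every finite colouring of $\Z$ has two points of the same colour whose difference lies in $S$, although some set of positive density has no such pair. One would also like to decide these properties by testing an explicit list of examples, as in Katznelson's question on Bohr sets \cite{Ka}.

In Euclidean space one looks for congruent copies. For $d\ge2$, a set of positive upper density in $\R^d$ realizes all large distances \cite{FKW}, and contains all large dilates of any non-degenerate simplex with at most $d$ vertices \cite{Bo}. Certain distance graphs were treated in \cite{LM}. Recently Magyar and Sun \cite{MS} obtained all large dilates of any spherical configuration, provided that $d$ is large in terms of the configuration.

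In the other direction, Bourgain \cite{Bo} observed that the set of $x$ for which $|x|^2$ is close to an integer misses three-term progressions of arbitrarily large gap length. Graham extended this as follows.

\begin{thm}[Graham \cite{Gr}]
If a finite set $X\subseteq\R^d$ lies on no sphere, then some set of positive upper density contains no congruent copy of $\la X$ for an unbounded set of $\la$.
\end{thm}

Cook, Magyar and Pramanik \cite{CMP} set out to understand Bourgain's example. They showed that in high dimensions it disappears when gaps are measured in $\ell^p$, $1<p<\infty$, $p\neq2$; see \cite{DK} for longer progressions. All these results suggest that a Euclidean density theorem can fail only for an algebraic reason. Each of them concerns the dilates of one specific pattern.

We prove this principle for every family of $k$-point configurations whose distances are bounded below. The family need not consist of dilates, need have no regularity, and its shapes may degenerate in any way. It follows that colouring and density theorems for such families are equivalent.

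The closest earlier work is \cite{MS}, which uses local Gowers norms and nilsequences for a fixed spherical set in high dimension. We rely on the inverse theorem \cite{GTZ}, the equidistribution theorem \cite{GT}, concatenation \cite{TZ} and PET induction \cite{Be,Le}. We also borrow the almost periodic representation of dual functions from \cite{Ta}, and the use of invariance of limit measures along curves from work such as \cite{KSS}.

\section{Main results}

Let $\FF$ be a family of $k$-point subsets of $\R^d$. It is \emph{separated} if distinct points of each member are at distance at least $1$. A \emph{copy} is a set $x+Ry$ with $x\in\R^d$, $R\in SO(d)$ and $y\in\FF$.

A \emph{nilmanifold} is a quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice, with a fixed metric. A map $g:\R^d\to G$ is a \emph{polynomial of degree $\le D$} if $\log g$ is one. It defines the \emph{nil-Bohr sets}
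\[B(g,\eps)=\{x\in\R^d:\ \operatorname{dist}(g(x)\Gamma,g(0)\Gamma)\le\eps\}.\]
Bourgain's set is the case $G/\Gamma=\R/\Z$, $g(x)=|x|^2$.

\begin{thm}\label{main}
Let $d,k\ge2$ and let $\FF$ be any separated family of $k$-point subsets of $\R^d$. The following are equivalent.
\begin{enumerate}[(i)]
\item For every $\delta>0$ and all $N\ge N(\delta)$, every measurable $A\subseteq[0,N]^d$ with $|A|\ge\delta N^d$ contains a copy.
\item For every $r$ there is $N$ such that every measurable $r$-colouring of $[0,N]^d$ has a monochromatic copy.
\item For all $G/\Gamma$, $D$ and $\eps>0$ there is $N$ such that $B(g,\eps)\cap[-N,N]^d$ contains a copy for every polynomial $g$ of degree $\le D$.
\end{enumerate}
\end{thm}

By compactness, a theorem about arbitrary finite colourings has finite witnesses, and so implies (ii). This gives the following.

\begin{cor}\label{transfer}
Let $d\ge2$ and let $\FF$ be separated. If every finite colouring of $\R^d$ has a monochromatic copy, then every measurable set of positive upper Banach density contains a copy.
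\end{cor}

For instance, let $S\subseteq\mathbb N$ be any set such that every finite colouring of $\mathbb N$ has a monochromatic $k$-term progression with difference in $S$. Then every planar set of positive density contains a $k$-term progression whose Euclidean gap lies in $S$.

\emph{Remarks.}
\begin{enumerate}[(a)]
\item The theorem fails for $d=1$. Take $\FF=\{\{0,s\}:s\in S\}$ with K\v{r}\'i\v{z}'s set $S$, and thicken the corresponding dense set of integers by $[0,1)$.
\item Condition (iii) can be checked by algebra. As an illustration, in Section \ref{sph} we verify it for dilates of a spherical set. This gives the conclusion of \cite{MS} in every dimension $d\ge2$ in which the set lies.
\item The proof gives no bounds. We do not know whether separation can be dropped.
\end{enumerate}

The analytic content is the next theorem. For $f$ on a torus $\R^d/N\Z^d$ put
\[n_{r,s}(f)=\E_x\,\|f(x+r\,\cdot)\mathbf 1_{[0,1]^d}\|_{U^s(\R^d)}.\]

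\begin{thm}\label{gvn}
For $d,k\ge2$ and $\eps>0$ there are $s$ and $\eta>0$ with the following property. Let $y_1,\dots,y_k\in\R^d$ have mutual distances at least $\la>0$, and let $f_j:\R^d/N\Z^d\to[-1,1]$ be measurable. If $n_{\la,s}(f_1)\le\eta$, then
\[\E_{R\in SO(d)}\Big|\E_x\prod_jf_j(x+Ry_j)\Big|\le\eps.\]
\end{thm}

No upper bound is placed on the ratios of the distances. This is what allows arbitrary families in Theorem \ref{main}.

\subsection{Overview of proof}

\subsubsection{Local factors}
We work in a countably saturated nonstandard model. A \emph{scale} is a positive hyperreal. We write $a\ll b$ if $a/b$ is infinitesimal, $a\lesssim b$ if it is limited, and $a\approx b$ if $a$ and $b$ are infinitely close. Functions on internal tori are real, bounded and Loeb measurable, and we pass freely to internal lifts. Averages of such functions are Loeb integrals, to which Keisler's Fubini theorem applies. A cube is treated as a torus when the translations involved are negligible compared with its side.

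Let $T^hf=f(\cdot+h)$ and $\Delta_hf=\prod_{\omega\in\{0,1\}^s}T^{\omega\cdot h}f$ for $h=(h_1,\dots,h_s)$. Given scales $\mathbf r=(r_1,\dots,r_s)$, take independent centred Gaussian vectors $h_i$ of variance $r_i^2$ and put
\[\|f\|_{\mathbf r}^{2^s}=\E_h\E_x\,\Delta_hf(x).\]
A \emph{dual function} is an average $\E_h\prod_{\omega\ne0}T^{\omega\cdot h}f_\omega$, where the variances may be changed by standard factors. We use four known facts.

\smallskip\noindent\textbf{(U1)} By Plancherel's theorem, $\|f\|_{\mathbf r}$ decreases in each $r_i$, and its vanishing is unaffected by standard factors. A product of dual functions is an average of dual functions, by the substitution $h'=h+a$. Their closed span is therefore $L^2(\ZZ(\mathbf r))$ for a translation invariant $\si$-algebra $\ZZ(\mathbf r)$. By the Gowers--Cauchy--Schwarz inequality, $f\perp\ZZ(\mathbf r)$ exactly when $\|f\|_{\mathbf r}=0$.

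Put $\ZZ_r=\bigvee_s\ZZ(r,\dots,r)$. These algebras decrease as $r$ grows, and any given $f$ is $\ZZ_r$-measurable for small enough $r$. The property $f\perp\ZZ_r$ passes to $\Delta_hf$ for almost every Gaussian $h$ of scale $r$. It also passes to the restriction of $f$ to almost every cube of a grid of side $\gtrsim r$.

\smallskip\noindent\textbf{(U2)} We have $f\perp\ZZ_r$ if and only if $n_{r,s}(f)\approx0$ for all $s$. Both conditions concern weighted averages over parallelepipeds, and one changes the weight by expanding it in characters or in translates of a Gaussian.

\smallskip\noindent\textbf{(U3)} A \emph{nilsequence} is a function $F(g(x)\Gamma)$, where $G/\Gamma$ and the continuous function $F$ are standard, and $g$ has standard degree and hyperreal coefficients. Every bounded $\ZZ_r$-measurable function is an $L^2$-limit of \emph{piecewise} nilsequences. These have the same form, with $g$ depending internally on the cube of a grid of side comparable to $r$.

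Indeed, by \cite{GTZ} a bounded function on an interval of integers with large $U^s$ norm correlates with a Lipschitz nilsequence of bounded complexity. Approximate a function on the unit cube by a step function of mesh $1/M$, and embed the grid in $\Z$ by a Freiman isomorphism. We get correlation with $F(g(\lfloor Mx\rfloor)\Gamma)$. After a continuous cutoff in the fractional part of $Mx$, this is a nilsequence in the real variable $x$, on the group $\operatorname{poly}(\R^d,G)\rtimes\R^d$ with lattice $\operatorname{poly}(\Z^d,\Gamma)\rtimes\Z^d$. So a function orthogonal to the algebra of piecewise nilsequences is orthogonal to $\ZZ_r$.

\smallskip\noindent\textbf{(U4)} For centred, possibly degenerate parallelepipeds $Q_l$, define $\|f\|_{(Q_l)_l}$ as above, with $h_l$ the difference of two uniform points of $Q_l$. Let the $Q_l$ depend on a random parameter $a$. The Bessel inequality for box norms of Tao and Ziegler \cite{TZ}, with progressions replaced by their continuous limits, states that for $|f|\le1$
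\[\E_{a,a'}\|f\|_{(\eps Q_l(a)+\eps Q_{l'}(a'))_{l,l'}}\le\eps\quad\Longrightarrow\quad\E_a\|f\|_{(Q_l(a))_l}\le c(\eps).\]
Here $c(\eps)\to0$ as $\eps\to0$, at a rate depending only on the number and ranks of the $Q_l$. Iterating it gives the following. Suppose that for some $n$ and almost all $a_1,\dots,a_n$, every sum $Q_{l_1}(a_1)+\dots+Q_{l_n}(a_n)$ contains a ball of radius $\gtrsim r$. If $f\perp\ZZ_r$, then $\|f\|_{(Q_l(a))_l}=0$ for almost every $a$.

\subsubsection{Three propositions}

\begin{prop}\label{mainterm}
Assume {\rm(iii)}. Let $Q$ be a cube of unlimited side $L$, and let $\psi:Q\to[0,1]$ be a nonzero $L^2$-limit of nilsequences. Then there is $y\in{}^*\FF$, with unlimited mutual distances and diameter $\ll L$, such that $\E_R\E_{x\in Q}\prod_j\psi(x+Ry_j)>0$.
\end{prop}

\begin{prop}\label{synd}
Condition {\rm(ii)} implies {\rm(iii)}.
\end{prop}

\begin{prop}\label{error}
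Let $y_1,\dots,y_k\in{}^*\R^d$ have mutual distances at least $\la$. If some $f_j\perp\ZZ_\la$, then $\E_x\prod_jf_j(x+Ry_j)=0$ for almost every $R$.
\end{prop}

By (U2), Proposition \ref{error} is the nonstandard form of Theorem \ref{gvn}.

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (i) implies (ii), so it remains to deduce (i) from (iii). If (i) fails, there are an unlimited $N$ and an internal $A\subseteq[0,N]^d$ of positive Loeb measure containing no copy of a member of ${}^*\FF$.

Let $\psi$ be the conditional expectation of $\mathbf 1_A$ on the join of all $\ZZ_r$ with $r$ unlimited, and let $f=\mathbf 1_A-\psi$. Countably many of these algebras suffice to measure $\psi$. By saturation, $\psi$ is thus $\ZZ_L$-measurable for one unlimited $L$ with $N/L$ an integer. By overspill, $\|f\|_{r,\dots,r}\to0$ as $r\to\infty$ through standard values.

For almost every cube $Q$ of the grid of side $L$, the function $\psi$ is an $L^2(Q)$-limit of nilsequences, by (U3). On almost every $Q$ the seminorms of $f$ also tend to zero, since they are monotone in $r$ and tend to zero on average. On such a cube $f\perp\ZZ_\la$ for every unlimited $\la$.

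Choose such a $Q$ on which $\psi\neq0$, and take $y$ from Proposition \ref{mainterm}. By Proposition \ref{error}, we may replace each $\psi$ in the positive average by $\mathbf 1_A$. So $A$ contains a copy of $y$, a contradiction.
\end{proof}

\section{The main term}

\subsection{Equidistribution}
Let $I$ be a standard cube. Fix either $c=1$ and $w_0=0$, or an infinitesimal $c>0$ and a limited $w_0$. A function of $w\in{}^*I$ is \emph{tame} if it is a finite hyperreal combination of functions $\phi(w_0+cw)$ with $\phi$ standard and entire. Every nonconstant tame function has the form
\begin{equation}\label{tame}
a+M\,(p(w)+o(1)),
\end{equation}
with $p$ standard, analytic and nonconstant. The error and all its derivatives are infinitesimal for limited $w$. For $c=1$ this is the equivalence of norms in finite dimensions. For infinitesimal $c$ it follows from Taylor's formula, since a jet of finite order at $\st w_0$ is injective on the span of the $\phi$.

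A map $g$ into ${}^*G$ is tame if $\log g$ is. A \emph{horizontal character} is a continuous homomorphism $\eta:G\to\R$ with $\eta(\Gamma)\subseteq\Z$.

\begin{lemma}\label{equi}
Let $g$ be tame.
\begin{enumerate}[(a)]
\item If $\eta\circ g$ has unlimited oscillation on ${}^*I$ for every horizontal $\eta\ne0$, then the law of $\st(w,g(w)\Gamma)$ is the product of Lebesgue and Haar measure.
\item In general $g=\epsilon h\beta$, where $\epsilon$ is tame and limited, $\beta\in{}^*\Gamma$, and $h$ is a tame map into a standard rational subgroup $H$, in which it satisfies the hypothesis of {\rm(a)}.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\nu$ be the law. We induct on $\dim G$ and test $\nu$ on functions transforming by a character $\chi$ of the centre. If $\chi$ kills a connected rational central subgroup of positive dimension, the induction hypothesis applies. So assume that the centre is one-dimensional, that $\chi\ne1$, and that the average of $\nu$ over the centre is the product measure. Then the $\chi$-component of $\nu$ has a bounded density $\phi(w,z)$. We must show that $\phi=0$.

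For some coordinate $w_i$ we have $(\partial_ig)g^{-1}=M(X(w)+o(1))$, with $M$ unlimited and $X$ analytic and nonzero. Shifting $w_i$ by $t/M$ preserves $\st w$ and multiplies $g(w)$ on the left by $\exp(tX(w))$, up to an infinitesimal. So for almost every $w$, the function $\phi(w,\cdot)$ is fixed by $\exp(\R X)$ for some $X\neq0$.

If $X$ is not central, take $Y$ with $[X,Y]\ne0$, and the largest $n$ with $Y'=\operatorname{ad}_X^nY\ne0$. Since $\operatorname{Ad}(\exp tX)(t^{-n}Y)\to Y'/n!$, Mautner's argument shows that $\phi(w,\cdot)$ is fixed by $\exp(\R Y')$. Repeating this, we reach the centre. Hence $\phi=0$.

(b) Suppose that $\eta(\Gamma)=\Z$ and $\eta\circ g=n+b$, with $n\in{}^*\Z$ and $b$ limited. Choose $X$ with $\eta(\exp X)=1$ and $\beta\in{}^*\Gamma$ with $\eta(\beta)=n$. Then $\exp(-bX)g\beta^{-1}$ takes values in $\ker\eta$, and we induct on the dimension.
\end{proof}

Thus, conditionally on $\st w$, the law of $\st g(w)\Gamma$ is Haar measure on $(\st\epsilon(w))H\Gamma/\Gamma$. It depends continuously on $w$, and \emph{every} point $\st g(w)\Gamma$ lies in its support.

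\begin{proof}[Proof of Proposition \ref{mainterm}]
Write $\psi=\lim F_n(g_n(x)\Gamma_n)$ with $0\le F_n\le1$. Taking products, we may assume that the nilmanifolds $X_n$ and their orbits form an inverse system. Let $w\in[0,1]^d$ be the rescaled position of $x$ in $Q$, and let $m_{n,w}$ be the conditional law of $\st g_n(x)\Gamma_n$. Choose $x_1,x_2,\ldots\in Q$ whose images are dense in the support of the law of $\st(w,g_n(x)\Gamma_n)$, for every $n$.

\emph{Choice of $y$.} Apply (iii), by transfer and with small $\eps$, to the orbit
\[x\mapsto\big((g_n(x_i+x)\Gamma_n)_{i\le n},\ x/(10n)\bmod\Z^d\big).\]
We obtain a copy $y$ with limited coordinates such that $g_{n'}(x_i+y_j)\Gamma_{n'}$ is within $1/n$ of $g_{n'}(x_i)\Gamma_{n'}$ for all $n',i\le n$ and all $j$. Since $\FF$ is separated, the last coordinate of the orbit forces the mutual distances to exceed $n$. By saturation, a single copy $y$ with $|y_j|\le L^{1/2}$ has these properties for every $n$.

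Apply Lemma \ref{equi} to $(g_n(x+e^\tau y_j))_j$ as a function of $(w,\tau)$, where $\tau$ ranges over a small cube about $0$ in $\mathfrak{so}(d)$. The conditional laws $\nu_{n,w,\tau}$ on $X_n^k$ are homogeneous and continuous in $(w,\tau)$. Their marginals are $m_{n,w}$, because $|y_j|\ll L$. By the choice of $y$, the support of $\nu_{n,w,0}$ contains the diagonal over the support of $m_{n,w}$.

The functions $C_n(\tau)=\iint F_n^{\otimes k}\,d\nu_{n,w,\tau}\,dw$ are continuous. Since the marginals do not depend on $\tau$, they converge uniformly to a function $C(\tau)$. This is the conditional mean of $\prod_j\psi(x+e^\tau y_j)$ given $\st\tau$. So it suffices to prove that $C(0)>0$.

\emph{Positivity.} Fix $w$ and drop it from the notation. Let $m$ and $\nu$ be the inverse limits of $m_n$ and $\nu_n=\nu_{n,w,0}$. We show that $m(E)>0$ implies $\nu(E^k)>0$. Applied to the set where $\lim F_n>0$, this finishes the proof.

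Fix compatible points $a_n\in\operatorname{supp}m_n$. Then $m_n$ is Haar measure on an orbit $K_na_n$, and $\nu_n$ is Haar measure on an orbit $H_n(a_n,\dots,a_n)$. Here the groups are connected and $\operatorname{diag}K_n\le H_n\le K_n^k$. This has two consequences.

First, $m_n(E_n)>0$ implies $\nu_n(E_n^k)>0$. Indeed, $\nu_n$ dominates a multiple of an average of translates of the diagonal measure by small elements of $H_n$, and translation is continuous in $L^1(m_n)$.

Second, under $\nu$ and given the level $n$ coordinates $(z_1,\dots,z_k)$, the $j$th point has law $m(\cdot\mid z_j)$. To see this, let $n'>n$ and let $S\le K_{n'}$ be the stabilizer of $a_n$. The conditional measure of $\nu_{n'}$ over $(a_n,\dots,a_n)$ is invariant under $\operatorname{diag}S$. So its marginals equal the $S$-invariant measure on the fibre $Sa_{n'}$. The other conditional measures are translates of this one by $H_{n'}$.

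For large $n$, the set $E_n=\{z:m(E\mid z)>1-1/k\}$ has positive measure. By the second fact and the union bound, $E^k$ has positive conditional probability over $E_n^k$. By the first, $\nu(E^k)>0$.
\end{proof}

We next use a simple observation. The values of an additive map from $\Z^n$ to a finite-dimensional hyperreal space have only finitely many orders of magnitude, because vectors of different orders are linearly independent.

\begin{proof}[Proof of Proposition \ref{synd}]
It suffices to find a copy in $B(g,\eps)\cap[-N,N]^d$ when $N$ is unlimited and $g$ has hyperreal coefficients. Take unlimited scales $N\gg L_1\gg L_2\gg\cdots$. Consider all polynomial factorizations $g=\epsilon p\beta$ in which $\epsilon$ is limited on some $[0,L_n]^d$, $\beta\in{}^*\Gamma$, and $p$ has values in a rational subgroup $H$. Choose one with $\dim H$ minimal.

For every later scale $L$ in the list, $\epsilon(x)\approx\epsilon(0)$ when $|x|\lesssim L$. By minimality, $\eta\circ p$ has unlimited oscillation on $[0,L]^d$ for each horizontal character $\eta\ne0$ of $H$. By the observation, we can choose $L$ so that each homogeneous part of positive degree of each $\eta\circ p$ is either infinitesimal or unlimited on this cube. Let $P_\eta$ be the unlimited part of highest degree, say $m$. By Lemma \ref{equi}, there is $h\in[0,L]^d$ such that $\st(P_\eta(h)\bmod1)$ is irrational for every $\eta\ne0$.

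For $x\in[0,L^{1/2}]^d$, the coefficient of $i^m$ in $\eta(p(x+ih))$ is $P_\eta(h)+o(1)$. By \cite[Theorem 2.9]{GT}, if a polynomial sequence on $\{1,\dots,n\}$ is not $\delta$-equidistributed, then for some $\eta\ne0$ of size $O_\delta(1)$, all nonconstant coefficients of its image under $\eta$ lie within $O_\delta(1/n)$ of rationals with denominator $O_\delta(1)$. Hence the sequence $\st p(x+ih)\Gamma$, $i\in\mathbb N$, is equidistributed in $H\Gamma/\Gamma$. In particular $x+ih\in B(g,\eps)$ for some standard $i$.

The least such $i$ is an internal measurable function of $x$ with standard values, so it is bounded. It is therefore a finite colouring. By (ii) it has a monochromatic copy, whose translate by $ih$ lies in $B(g,\eps)\cap[-N,N]^d$.
\end{proof}

\subsection{An example}\label{sph}
Let $X=\{v_1,\dots,v_k\}$ lie on the unit sphere, and let $\FF$ consist of the sets $\la X$ for $\la$ in an unbounded set $S$ of large numbers. We check (iii). Given $g$ and an unlimited $N$, take unlimited $N\gg\la_1\gg\la_2\gg\cdots$ in ${}^*S$, and put $\pi_j(x,t,R)=x+tRv_j$.

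Consider $k$ polynomial factorizations $g=\epsilon_jp_j\beta_j$, with $\epsilon_j$ limited for $|x|\lesssim\la_n$, such that $p=(p_j\circ\pi_j)_j$ lies identically in a rational subgroup $H\le G^k$. Minimize $\dim H$ over all $n$. For all later $n$, each $\eta\circ p$ with $\eta\neq0$ horizontal on $H$ has unlimited oscillation on $|x|,|t|\le\la_n$. Otherwise, changing the $\beta_j$ makes it limited. The tuples of polynomials $(u_j)$ of bounded degree with $(u_j\circ\pi_j)_j\in\fh$ form a standard, dilation invariant, finite-dimensional space. So one such tuple, limited at scale $\la_n$, has the same image under $d\eta$ as $(\log p_j)$. Replacing $p_j$ by $\exp(-u_j)p_j$ then lowers $\dim H$.

Now $\eta\circ p=\sum_jP_j\circ\pi_j$ for real polynomials $P_j$. On such sums with the $P_j$ homogeneous of degree $m\ge1$, the oscillation on $\{t=1\}$ is a norm. If it were not, we would have $\sum_jP_j(x+Rv_j)=1$ identically. Averaging over rotations gives $\sum_ja_j|x+v_j|^m=1$, and the inversion $x\mapsto x/|x|^2$ turns this into the absurd identity $|x|^{-m}=1$.

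By the observation, for large $n$ one homogeneous part of each $\eta\circ p$ dominates at scale $\la_n$. Lemma \ref{equi} shows that $p$ restricted to $t=\la_n$ is equidistributed in $H\Gamma^k/\Gamma^k$. It therefore comes infinitely close to its value at $x=t=0$. As $\epsilon_j\approx\epsilon_j(0)$ at this scale, we get a copy of $\la_nX$ in $B(g,\eps)$.

\section{Error estimates}

Identify $\R^2$ with $\C$. For $v_1,\dots,v_k\in{}^*\C$ with least mutual distance $\si>0$, and an arc $\Theta$ of the unit circle, put
\[\Lambda_\Theta(f)=\E_{u\in\Theta}\E_x\prod_jf_j(x+uv_j).\]
We write $\Lambda$ when $\Theta$ is the whole circle.

\begin{prop}\label{plane}
If some $f_j\perp\ZZ_\si$, then $\Lambda(f)=0$.
\end{prop}

Applying this to the functions $\Delta_hf_j$ gives, for $r\le\si$,
\begin{equation}\label{prod}
f_1\perp\ZZ_r\quad\Longrightarrow\quad\prod_jT^{uv_j}f_j\perp\ZZ_r\ \text{ for almost every }u.
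\end{equation}

\begin{proof}[Proof of Proposition \ref{error}]
Let $f_1\perp\ZZ_\la$. Rotate $y$ so that its projections $v_j$ to the first coordinate plane have mutual distances $\gtrsim\la$. Write a random rotation as $R_0R_u$, where $R_0$ is random and $R_u$ rotates that plane. By (U4), for almost every $R_0$ all seminorms of $f_1$ at scale $\la$ along the plane $R_0\R^2$ vanish. Now apply \eqref{prod} on almost every translate of a very large square in this plane. The components of $R_0y_j$ normal to the plane only translate the $f_j$.
\end{proof}

We prove Proposition \ref{plane} by induction on $k$, so \eqref{prod} is available for fewer than $k$ points. Pass to a cover of the torus, cut it into squares comparable to the diameter of the configuration, and rescale. We may then assume that the torus is $\R^2/\Z^2$, that $v_1=0$, and that the diameter is $1/10$. The case $k=2$ follows from the Fourier decay of arc length, so let $k\ge3$.

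The plan is to pass from a very small scale $r$, where all $f_j$ are $\ZZ_r$-measurable, up to $r=\si$. Call $f$ \emph{$r$-smooth} if $T^ef=f$ in $L^2$ whenever $|e|\ll r$.

\begin{lemma}\label{step}
Let $r\le\rho$. Suppose that $\Lambda_\Theta(f)=0$ whenever all $f_j$ are $r$-smooth and one is orthogonal to $\ZZ_\rho$. Then the same holds with ``$\ZZ_r$-measurable'' in place of ``$r$-smooth''.
\end{lemma}

\begin{proof}
Let $\YY_i=\bigvee_m\ZZ(r^{(i)},\rho^{(m)})$, where superscripts denote repetition. Then $\YY_0=\ZZ_\rho$ and $\ZZ_r\subseteq\bigvee_i\YY_i$. By telescoping, it suffices to show that $\Lambda_\Theta(f)=0$ when all $f_j$ are $\YY_i$-measurable and, say, $f_1\perp\YY_{i-1}$.

Separating the first Gaussian variable, a dual function for $(r^{(i)},\rho^{(m)})$ takes the form $\E_h\,c_hT^h\phi$. Here $h$ is Gaussian of scale $r$, and $c_h$ is bounded and $\ZZ(r^{(i-1)},\rho^{(m)})$-measurable. Subtracting its expectation on $\YY_{i-1}$ amounts to doing the same to $\phi$. By approximation we may therefore assume that $f_j=\E_h\,c_{j,h}T^h\phi_j$ for all $j$, with $\phi_1\perp\YY_{i-1}$.

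Then $\Lambda_\Theta(f)$ is an average of inner products of
\[\Pi_{u,h}=\prod_jT^{uv_j+h_j}\phi_j\]
with $\ZZ(\mathbf r)$-measurable functions, where $\mathbf r=(r^{(i-1)},\rho^{(m)})$. With $h'$ Gaussian of scales $\mathbf r$,
\[\E_{u,h}\|\Pi_{u,h}\|_{\mathbf r}^{2^{i-1+m}}=\E_{h'}\Lambda_\Theta\big((\E_{h_j}T^{h_j}\Delta_{h'}\phi_j)_j\big).\]
The functions on the right are $r$-smooth. Since $\phi_1\perp\YY_{i-1}$, the first is orthogonal to $\ZZ_\rho$ for almost every $h'$. So the right side vanishes.
\end{proof}

The next lemma applies to any number of points from $2$ to $k$.

\begin{lemma}\label{gain}
For standard $b\in(0,1)$ there is a standard $\eps\in(0,1-b)$ with the following property. Let $r$ be infinitesimal, let the mutual distances lie in $[r^b,1]$, and let $|\Theta|\ge r^\eps$. If all $f_j$ are $r$-smooth, or all are $\ZZ_r$-measurable, and one is orthogonal to $\ZZ_{r^{1-\eps}}$, then $\Lambda_\Theta(f)=0$.
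\end{lemma}

\begin{proof}
By Lemma \ref{step} we may assume smoothness. Let $f_1\perp\ZZ_{r^{1-\eps}}$ and $|v_j|\le1$. Call $\st(\log|z|/\log r)$ the \emph{order} of $z$. The $\Q(i)$-span of the $v_j$ has at most $k$ finite orders $\beta_l$. Let $D=\lceil3/(1-b)\rceil$. If $\eps<(1-b)/10$ is small in terms of $b$ and $k$, there is a standard $\alpha\in(\frac{1-b}3,\frac{1-b}2)$ for which the numbers $\beta_l+n\alpha$, $1\le n\le D$, are distinct and more than $3\eps$ away from $1$.

Put $\ell=r^\alpha$. Then $\ell\ll|\Theta|$ and $\ell^{D+1}\ll r$. So in $\Lambda_\Theta$ we may replace $u$ by $ue^{i\ell\tau}$, average over $\tau\in[0,1]$, and truncate the exponential at degree $D$.

Every rational combination of the coefficients $v_j(i\ell)^n/n!$, $1\le n\le D$, has order greater than $1$ or less than $1-3\eps$. Apply to the coefficients a $\Q$-linear projection of their span whose kernel consists of the elements of order greater than $1$. This changes them by $\ll r$. We obtain
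\[\Lambda_\Theta(f)=\E_{u\in\Theta}\E_\tau\E_x\prod_jf_j(x+uq_j(\tau)),\]
where every nonzero rational combination of the nonconstant coefficients of the polynomials $q_j$ has order less than $1-3\eps$. The differences $q_j-q_{j'}$ are nonconstant, since $b+\alpha<1$.

PET induction \cite{Be} now applies. Repeated van der Corput inequalities in $\tau$, with shifts $h$, lead to a linear average, and the Cauchy--Schwarz inequality bounds that by a box seminorm of $f_1$. The directions of this seminorm are $ua_l(h)$, where the $a_l$ are nonzero polynomials whose coefficients are integer combinations of the nonconstant coefficients of the $q_j$. Thus, if $\Lambda_\Theta(f)\ne0$, then for some standard $\theta>0$ the seminorm of $f_1$ along the segments $ua_l(h)[-\theta,\theta]$ is positive on a set of $(u,h)$ of positive measure.

For almost every $h$ these segments have length $\gtrsim r^{1-3\eps}$. For two independent choices of $(u,h)$, any segment of the first almost surely makes an angle $\gtrsim r^\eps$ with any segment of the second. Their sum then contains a disc of radius $\gtrsim r^{1-2\eps}$. This contradicts (U4).
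\end{proof}

\begin{lemma}\label{poly}
Let $\si$ be infinitesimal and $n$ standard. If all $f_j$ are $\ZZ_{\si^n}$-measurable and one is orthogonal to $\ZZ_\si$, then $\Lambda(f)=0$.
\end{lemma}

\begin{proof}
Put $i$ and $j$ in the same cluster if $|v_i-v_j|\le\si^a$ for every standard $a<1$. There are at least two clusters. Choose a point $w_c$ in each cluster $c$. These points have mutual distances at least $\si^b$ for some standard $b<1$. Take $\eps$ from Lemma \ref{gain} for this $b$, and let $r=\si^{1+\eps/2}$.

Finitely many applications of Lemma \ref{gain}, with exponent $(1+\eps/2)^{-1}$ in place of $b$, replace the $f_j$ by conditional expectations that are $\ZZ_r$-measurable. By Lemma \ref{step} it remains to treat $r$-smooth $f_j$ with, say, $f_1\perp\ZZ_\si$.

Let $\Theta(u)$ be the arc of length $r^\eps$ centred at $u$. Along it, the points of one cluster move by $\ll r$ relative to each other. Hence $\Lambda(f)$ is the average over $u$ of the forms $\Lambda_{\Theta(u)}$ for the points $w_c$ and the $r$-smooth functions
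\[F_{c,u}=\prod_{j\in c}T^{u(v_j-w_c)}f_j.\]
For the cluster containing $1$, \eqref{prod} gives $F_{c,u}\perp\ZZ_\si$ for almost every $u$. Since $r^{1-\eps}\ge\si$, these forms vanish by Lemma \ref{gain}.
\end{proof}

Finitely many such steps cannot start from an arbitrary scale. To pass a limit of steps we need the following estimate, whose constants do not depend on the complexity of the functions. It is proved in Section \ref{nil}.

\begin{lemma}\label{uniform}
There are $s,A,C$, depending only on $k$, with the following property. If $\rho\ll\si^n$ for every standard $n$, and the $f_j$ are $\ZZ_\rho$-measurable and bounded by $1$, then $|\Lambda(f)|\le C\,\st n_{\rho^A,s}(f_j)$ for each $j$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{plane}]
A \emph{cut} is a nonempty proper initial segment $\kappa$ of the scales in $(0,\si]$. Put $\ZZ_\kappa^-=\bigcap_{r\in\kappa}\ZZ_r$ and $\ZZ_\kappa^+=\bigvee_{r\notin\kappa}\ZZ_r$.

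\emph{Jumps.} We claim that $\Lambda(f)=0$ if all $f_j$ are $\ZZ_\kappa^-$-measurable and one of them, say $f_1$, is orthogonal to $\ZZ_\kappa^+$.

If some $r\in\kappa$ satisfies $r\gtrsim\si^n$ for a standard $n$, then either $\si$ is not infinitesimal and $\ZZ_r=\ZZ_\si$, or Lemma \ref{poly} applies. Suppose there is no such $r$, and take $\eps$ from Lemma \ref{gain} with $b=1/2$. If $r^{1-\eps}\notin\kappa$ for some $r\in\kappa$, that lemma applies.

In the remaining case $\kappa$ consists of infinitesimals and is closed under standard roots. It has no supremum, so it is not internal. If $\Lambda(f)\ne0$, Lemma \ref{uniform} gives a standard $c>0$ with $n_{r,s}(f_1)\ge c$ for all $r\in\kappa$. This internal condition must also hold for some $r\notin\kappa$, contradicting (U2).

\emph{Small increments.} Let $\ZZ\subseteq\ZZ'$ be two of the algebras $\ZZ_r,\ZZ_\kappa^\pm$. Write $\E(f_j|\ZZ')=\E(f_j|\ZZ)+d_j$ and $a^2=\sum_j\|d_j\|_2^2$. For $|f_j|\le1$ we claim that, with an absolute $c>0$,
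\begin{equation}\label{small}
|\Lambda(\E(f|\ZZ'))-\Lambda(\E(f|\ZZ))|\le Ca^{2+c}.
\end{equation}

Expand by multilinearity. Every term containing both a factor $d_i$ and a factor $\E(f_j|\ZZ)$ vanishes. For $\ZZ=\ZZ_r$ this is \eqref{prod} for the points other than $v_j$, and the other cases follow by martingale convergence. Only $\Lambda(d_1,\dots,d_k)$ remains.

Relabel so that $|v_1-v_2|=1/10$. The region where $|d_1|$ or $|d_2|$ is at most $a^\theta$ contributes $O(a^{2+\theta})$, by the Cauchy--Schwarz inequality and $k\ge3$. Elsewhere the first two points lie in sets of measure at most $\mu=a^{2-2\theta}$. Splitting arc length at frequency $M$ bounds the probability of this by $O(M^2\mu^2+M^{-1/2}\mu)$, which is $O(\mu^{6/5})$ for the best $M$. Taking $\theta$ small proves \eqref{small}.

\emph{Summation.} Put $e(\ZZ)=\sum_j\|\E(f_j|\ZZ)\|_2^2$, and choose $r_0$ such that all $f_j$ are $\ZZ_{r_0}$-measurable. Fix $\eta>0$. For each multiple $t$ of $\eta$ in $(e(\ZZ_\si),e(\ZZ_{r_0})]$ take the cut $\kappa=\{r:e(\ZZ_r)\ge t\}$. It satisfies $e(\ZZ_\kappa^+)\le t\le e(\ZZ_\kappa^-)$.

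These cuts give a finite chain from $\ZZ_\si$ to $\ZZ_{r_0}$. Each link is either a jump from $\ZZ_\kappa^+$ to $\ZZ_\kappa^-$, or raises $e$ by at most $\eta$. The jumps do not change $\Lambda$. By \eqref{small}, the other links change it by $O(\eta^{c/2})$ in total. Hence $\Lambda(f)=\Lambda(\E(f|\ZZ_\si))=0$.
\end{proof}

\section{A result on nilsequences}\label{nil}

Here we prove Lemma \ref{uniform}. We show that only nilsequences of bounded step and bounded degree can interact, and then use the following inequality.

\begin{lemma}\label{pet}
Let $Y=H/\Gamma$ be a nilmanifold of step at most $k$. Let $u_1,\dots,u_k:\R^2\to H$ be polynomials of degree at most $D$, and let $|F_j|\le1$. For real $f$ bounded by $1$ and supported in the unit square,
\[\Big|\int f(x)\int_Y\prod_jF_j(u_j(x)y)\,dy\,dx\Big|\le C\|f\|_{U^s},\]
where $s$ and $C$ depend only on $k$ and $D$.
\end{lemma}

\begin{proof}
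This is Leibman's form of PET induction \cite{Le}. Let $\fh^l$ be the lower central series. Let $P_i$ consist of the maps $\exp\sum_lp_l$, where $p_l$ is an $\fh^l$-valued polynomial of degree at most $Dl-i$. The $P_i$ are normal subgroups of $P_0$, the group $P_{Dk+1}$ is trivial, and translations of $x$ act trivially on $P_i/P_{i+1}$. The \emph{type} of a finite set $U\subseteq P_0$ is $(n_0,\dots,n_{Dk})$, where $n_i$ counts the nontrivial cosets of $P_{i+1}$ in $P_i$ that meet $U$.

The integral is unchanged if all $u_j$ are multiplied on the right by one map. So assume $1\in U=\{u_j\}$, merging equal elements. If $U=\{1\}$ we are done with $s=1$. Otherwise, the Cauchy--Schwarz inequality in $y$ bounds the square of the integral by an integral over $h$ of similar expressions. In these, $f$ is replaced by $\Delta_hf$, and $U$ by
\[\{uw^{-1},\ u(\cdot+h)w^{-1}:\ u\in U\setminus\{1\}\}.\]
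Choose $w\in U\setminus\{1\}$ lying in $P_i$ with $i$ maximal. Then $n_0,\dots,n_{i-1}$ are unchanged, $n_i$ drops, and $|U|$ at most doubles. Induction on the type in lexicographic order completes the proof.
\end{proof}

Let $\rho$ be as in Lemma \ref{uniform}. Write $u=e^{it}$ and $\pi_j(x,t)=x+uv_j$. A \emph{cell} is a cube in $(x,t)$ of side $c\in[\rho^2,\rho]$. The functions we consider on a cell are hyperreal combinations of the functions $x^\gamma e^{int}$, and so are tame after rescaling.

Call such a function \emph{moderate} if it is $O(\rho^{-C})$ on the cell, with $C$ depending only on $k$. By \eqref{tame}, it and its derivatives of order $O_k(1)$ are then moderate on every limited enlargement of the cell. A polynomial attached to the index $j$ is moderate if its composition with $\pi_j$ is. A group-valued map is moderate if its logarithm is.

\begin{lemma}\label{wr}
Let the $P_j$ be real polynomials of standard degree. If $\sum_jP_j\circ\pi_j$ is moderate, then so are all derivatives of order $k(k-1)$ of each $P_j$.
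\end{lemma}

\begin{proof}
Let $\partial,\bar\partial$ be the complex derivatives. Then
\[\partial_t^n(P_j\circ\pi_j)=\big(p_n(uv_j\partial,\bar u\bar v_j\bar\partial)P_j\big)\circ\pi_j,\]
where $p_n(a,b)=i^n(a-b)^n$ plus terms of lower degree. Let $W$ be the determinant of these commuting operators, for $0\le n<k$ and $1\le j\le k$. By Cramer's rule, $(WP_j)\circ\pi_j$ is moderate.

The operator $W$ is a trigonometric polynomial in $t$ of degree $m=\binom k2$. Its coefficient of $u^m$ is $i^mV\partial^m$, where $V$ is the Vandermonde determinant of the $v_j$. Fix $z=\pi_j(x,t)$ and let $t$ vary over an interval of length $c$. Interpolation shows that $V\partial^mP_j$ is moderate. Since $|V|\ge\si^m\ge\rho$, so is $\partial^mP_j$, and so is its conjugate $\bar\partial^mP_j$. Every monomial of degree $2m$ in $\partial,\bar\partial$ is a multiple of $\partial^m$ or $\bar\partial^m$.
\end{proof}

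\begin{lemma}\label{deg}
Let $G=G_1\times\dots\times G_k$ have step at most $k$. Let $H\le G$ be connected, project onto each $G_j$, and meet each $G_j$ trivially. Suppose that $p_j$ are $G_j$-valued polynomials and $p=(p_j\circ\pi_j)_j=\epsilon h$, with $\epsilon$ moderate and $h$ valued in $H$. Then $p_j=e_jq_j$, where $e_j$ is a moderate polynomial and $q_j$ has degree $O_k(1)$.
\end{lemma}

\begin{proof}
Let $0=\fz_0\subseteq\dots\subseteq\fz_k=\fg$ be the upper central series. By induction on $i$,
\begin{equation}\label{inj}
\fg_j\cap(\fh+\fz_i)\subseteq\fz_i.
\end{equation}
Indeed, if $X$ lies in the left side then $[X,\fg_j]=[X,\fh]\subseteq\fg_j\cap(\fh+\fz_{i-1})$.

We show by downward induction on $i$ that, after multiplying the $p_j$ on the left by moderate polynomials, each $\log p_j$ has degree $O_k(1)$ modulo $\fz_i$. Such multiplications preserve the hypothesis, because the step is bounded. The case $i=k$ is trivial. For the inductive step work modulo $\fz_{i-1}$, and let $\fz$ be the centre there. Write $p_j=a_j\exp b_j$, where $a_j$ has degree $O_k(1)$ and $b_j$ is a polynomial with values in $\fz\cap\fg_j$.

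Put $\mathfrak k=\fh+\fz$, and choose complements $\mathfrak m_l$ of $(\mathfrak k\cap\fg^l)+\fg^{l+1}$ in the terms $\fg^l$ of the lower central series. Working down this series, each $g$ has a unique expression
\[g=\exp m_1\cdots\exp m_k\exp X,\qquad m_l\in\mathfrak m_l,\quad X\in\mathfrak k.\]
Here $X$ is a polynomial of degree $O_k(1)$ in $\log g$. Let $\Psi(g)=X\bmod\fh$. Since $[\mathfrak k,\mathfrak k]\subseteq\fh$, we have $\Psi(gh)=\Psi(g)$ for $h\in H$, and $\Psi(g\exp b)=\Psi(g)+b$ for $b\in\fz$. Therefore
\[\sum_jb_j\circ\pi_j\equiv\Psi(\epsilon)-\Psi\big((a_j\circ\pi_j)_j\big)\pmod{\fh}.\]

The first term on the right is moderate, and the second is killed by $O_k(1)$ derivatives in $x$. By \eqref{inj}, every linear functional on $\fz\cap\fg_j$ extends to one vanishing on $\fh$. So Lemma \ref{wr} shows that all derivatives of $b_j$ of some order $O_k(1)$ are moderate. By Taylor's formula, $b_j$ is the sum of a polynomial of degree $O_k(1)$ and a moderate one. Remove the latter by left multiplication.
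\end{proof}

\begin{proof}[Proof of Lemma \ref{uniform}]
We prove the bound for $j=1$. By (U3) we may assume that $f_j=F_j(g_j(x)\Gamma_j)$ is a piecewise nilsequence at scale $\rho$, with $|F_j|\le1$.

\emph{Pairs are independent.} Consider the functions $\phi=F(g_j(x)\Gamma_j)$, with $F$ in countable dense sets. Under the spectral measure of each $\phi$, the variable $\st(\log|\xi|/\log\rho^{-1})$ has countably many atoms. Choose a standard $\alpha\in(1,2)$ that is none of them, and partition $(x,t)$-space into cells of side $c=\rho^\alpha$. For almost every cell, each $\pi_j$ stays in one cube of the grid, so the $g_j$ are polynomials there.

As $\rho\ll\si^n$ for all $n$, we have $\phi=\phi^\flat+\phi^\sharp$ in $L^2$, with frequencies $\ll1/c$ and $\gg1/(\si c)$ respectively. The function $\phi^\flat\circ\pi_i$ is constant on almost every cell. If $J$ is a random interval of length comparable to $c$, and $i\ne j$, then
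\[\E_J\big|\E_{t\in J}\exp\big(2\pi\sqrt{-1}\,\xi\cdot u(v_i-v_j)\big)\big|^2\approx0\qquad\text{for }|\xi|\gg1/(\si c).\]
Hence $\E_J\|\E_{t\in J}T^{u(v_i-v_j)}\phi^\sharp\|_2=0$.

Let $w$ be the rescaled position in a cell. It follows that on almost every cell $\phi^\sharp\circ\pi_i$ is orthogonal to $\theta(w)\,\phi'\circ\pi_j$, for all continuous $\theta$ and all $\phi'$ in our list. To see this, approximate $\theta$ by a step function whose $t$-steps are much shorter than its $x$-steps, and absorb the cutoffs in $x$, together with a sign for each cell, into $\phi'$. Thus on almost every cell, $\st g_i(\pi_i)\Gamma_i$ is independent of $\st(w,g_j(\pi_j)\Gamma_j)$ for all $i\ne j$.

\emph{Bounded step and degree.} Fix such a cell, and factor $(g_j\circ\pi_j)_j=\epsilon h\beta$ with $h$ equidistributed in $H$, by Lemma \ref{equi}. Let $G_j$ now denote the $j$th projection of $H$, and let $H_j$ be the kernel of that projection. By independence, $H$ projects onto each $G_i\times G_j$. So $H_i$ projects onto $G_j$ for $i\ne j$.

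Let $N_j=H\cap G_j$, a connected rational normal subgroup of $G_j$, and use bars for images modulo $\prod_jN_j$. An iterated commutator of elements taken from each $\bar H_i$, $i\neq j$, lies in $\bar H\cap\bar G_j$, which is trivial. Hence each $\bar G_j$ has step at most $k$.

Fix a value $t_0$ of $t$ in the cell, and put $p_j(z)=h_j(z-e^{it_0}v_j,t_0)$. Comparing the two resulting factorizations of $g_j$ gives $p_j\circ\pi_j=\epsilon_j'h_j$, with $\epsilon_j'$ limited and $G_j$-valued. Lemma \ref{deg} applies to the $\bar p_j$.

Take $A$ large in terms of $k$, and put $r=\rho^A$. On a square $B$ of side $r$, a moderate map $e$ satisfies $e(x)e(x')^{-1}\approx1$. So for fixed $t$ and $x\in B$,
\begin{equation}\label{bd}
\bar h_j(x,t)=o_j(x)\,q_j(x),\qquad o_j(x)\approx1,\quad\deg q_j=O_k(1).
\end{equation}

\emph{The dual function.} With $\Gamma=\prod_j\Gamma_j$, define on the cell
\[\Phi(x,t)=\int_{H_1/(H_1\cap\Gamma)}\prod_{j\ge2}F_j\big(\epsilon_j(x,t)h_j(x,t)y_j\Gamma_j\big)\,dy.\]
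The subgroup $H_1$ is normal in $H$ and does not move the first coordinate. By the equidistribution of $h$, the averages of $\prod_jf_j\circ\pi_j$ and of $(f_1\circ\pi_1)\Phi$ over the cell are therefore equal.

Since $N_j\le H_1$ for $j\ge2$, we may average each factor in $\Phi$ over $N_j$ and pass to $\bar H_1$. Fix $t$ and $B$. Then $\epsilon$ is infinitely close to a constant. The polynomial $q_j$ in \eqref{bd} lifts to a polynomial $u_j$ of the same degree in $\bar H_1$, because $\bar H_1$ projects onto $\bar G_j$. So on $B$,
\[\Phi(x,t)\approx\int_Y\prod_{j\ge2}F_j'(u_j(x)y)\,dy,\]
where $Y$ is the nilmanifold of $\bar H_1$ and $|F_j'|\le1$.

By Lemma \ref{pet}, the average of $(f_1\circ\pi_1)\Phi$ over $B$ is at most $C$ times the rescaled $U^s$ norm of $f_1$ on $B+uv_1$. Here $s$ and $C$ depend only on $k$. Averaging over the position of $B$, over $t$, and over the cells gives $|\Lambda(f)|\le C\,\st n_{r,s}(f_1)$.
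\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7 (1987), 337--349.

\bibitem{Bo} J. Bourgain, \emph{A Szemer\'edi type theorem for sets of positive density in $\R^k$}, Israel J. Math. 54 (1986), 307--316.

\bibitem{CMP} B. Cook, \'A. Magyar, M. Pramanik, \emph{A Roth-type theorem for dense subsets of $\R^d$}, Bull. London Math. Soc. 49 (2017), 676--689.

\bibitem{DK} P. Durcik, V. Kova\v{c}, \emph{A Szemer\'edi-type theorem for subsets of the unit cube}, Anal. PDE 15 (2022), 507--549.

\bibitem{FKW} H. Furstenberg, Y. Katznelson, B. Weiss, \emph{Ergodic theory and configurations in sets of positive density}, Mathematics of Ramsey Theory, Springer, 1990, 184--198.

\bibitem{Gr} R. L. Graham, \emph{Recent trends in Euclidean Ramsey theory}, Discrete Math. 136 (1994), 119--127.

\bibitem{GT} B. Green, T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540.

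\bibitem{GTZ} B. Green, T. Tao, T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012), 1231--1372.

\bibitem{Ka} Y. Katznelson, \emph{Chromatic numbers of Cayley graphs on $\Z$ and recurrence}, Combinatorica 21 (2001), 211--219.

\bibitem{KSS} B. Kra, N. Shah, W. Sun, \emph{Equidistribution of dilated curves on nilmanifolds}, arXiv:1712.02907.

\bibitem{Kr} I. K\v{r}\'i\v{z}, \emph{Large independent sets in shift-invariant graphs}, Graphs Combin. 3 (1987), 145--158.

\bibitem{Le} A. Leibman, \emph{Multiple recurrence theorem for measure preserving actions of a nilpotent group}, Geom. Funct. Anal. 8 (1998), 853--931.

\bibitem{LM} N. Lyall, \'A. Magyar, \emph{Distance graphs and sets of positive upper density in $\R^d$}, arXiv:1803.08916.

\bibitem{MS} \'A. Magyar, W. Sun, \emph{Spherical point configurations in sets of positive density}, arXiv:2612.46769.

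\bibitem{Ta} T. Tao, \emph{A quantitative ergodic theory proof of Szemer\'edi's theorem}, Electron. J. Combin. 13 (2006), R99.

\bibitem{TZ} T. Tao, T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. (2016), Paper 13.

\end{thebibliography}
\end{document}
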